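\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tw}{\tilde{\omega}}

\title{The failure of the Calabi--Yau theorem on some compact almost K\"ahler four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Yau's theorem does not extend to almost K\"ahler structures in real dimension four, even for smooth data. We construct a compact almost K\"ahler four-manifold and a smooth positive volume form for which the Calabi--Yau equation has no solution, although the cohomology class is allowed to move, as usual, by self-dual harmonic forms. On a compact orbifold with ten isolated singular points, we find a smooth positive volume form for which there is no solution in any cohomology class. Given $p>1$, the data can be chosen so that there is not even an $L^p$ solution. We also show that the Laplacian estimate fails for a family of right hand sides converging in $C^\infty$. The obstruction is a pseudoholomorphic curve of positive self-intersection which the equation forces to collapse.
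\end{abstract}

\section{Introduction}
This paper is about the existence and regularity of symplectic forms with prescribed volume form. Let $(M,\Omega,J)$ be a compact almost K\"ahler manifold of real dimension four. This means that $\Omega$ is a symplectic form, $J$ is an almost complex structure, and $g=\Omega(\cdot,J\cdot)$ is a Riemannian metric. Given a real function $F$, the Calabi--Yau equation asks for a two-form $\tw$ and a constant $b$ such that
\begin{equation}\label{CY}
\left\{\begin{array}{l}
\tw^2=e^{F+b}\,\Omega^2,\\[2pt]
d\tw=0,\\[2pt]
\tw\ \text{is a positive $(1,1)$-form with respect to $J$}.
\end{array}\right.
\end{equation}
We write $\tr_\Omega\tw=2\,\tw\wedge\Omega/\Omega^2$. We denote by $H^+_g\subset H^2(M,\R)$ the space of classes of self-dual harmonic two-forms. It contains $[\Omega]$ and has dimension $b^+$.

When $J$ is integrable and $[\tw]=[\Omega]$, equation \eqref{CY} is the complex Monge--Amp\`ere equation, which was solved by Yau \cite{Ya}. A bound for $\tr_\Omega\tw$ is called a Laplacian estimate. Chen--He \cite{CH} obtained it for $F\in W^{1,p}$ with $p$ larger than the real dimension, and Li--Wang--Zheng \cite{LWZ} recently obtained it for H\"older continuous $F$.

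One way to drop the K\"ahler condition is to keep a scalar potential and give up closedness. For this equation, Tosatti--Weinkove \cite{TW1} proved existence on Hermitian manifolds, and Chu--Tosatti--Weinkove \cite{CTW} proved it on almost Hermitian manifolds. Chu \cite{Chu} carried the theorem of Chen--He over to all Hermitian surfaces and to a class of Hermitian manifolds of higher dimension. By recent work of Miao and Shen, described in \cite[Section 1.1]{Se}, Dini continuity of $F$ suffices on every compact almost Hermitian manifold. So in this direction torsion is no obstruction.

The other way is to keep closedness and give up integrability, which leads to \eqref{CY}. Here the natural side condition is
\begin{equation}\label{class}
[\tw]\in[\Omega]+H^+,
\end{equation}
where $H^+$ is a maximal positive subspace for the intersection form, for instance $H^+_g$. Donaldson \cite{Do} showed that under this condition, for a given volume form, solutions are unique and persist under small changes of the data. For a K\"ahler surface and $H^+=H^+_g$ one recovers Yau's problem. Weinkove \cite{We} proved existence when the Nijenhuis tensor is small. Tosatti--Weinkove--Yau \cite{TWY} reduced the a priori estimates to an integral bound for a scalar function and proved them under a curvature assumption. The equation has also been solved for symmetric data on the Kodaira--Thurston manifold and on other torus bundles \cite{TW2,FLSV,BFV}. Delano\"e \cite{De} proved nonexistence for a different almost complex equation, in which the unknown form need not be of type $(1,1)$. We know of no earlier smooth counterexample for \eqref{CY} and \eqref{class} with $H^+=H^+_g$.

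Our examples also exclude weak solutions, in the following sense.

\begin{definition}\label{weak}
Let $p\ge1$. An \emph{$L^p$ solution} of \eqref{CY} is a two-form $\tw$ with $L^p$ coefficients, together with a constant $b$, such that $d\tw=0$ as a current, the other two conditions in \eqref{CY} hold almost everywhere, and $[\tw]^2=\int_Me^{F+b}\Omega^2$.
\end{definition}

\begin{remark}
For $p\geq2$ the last condition is automatic, because a closed $L^2$ form is an $L^2$ limit of smooth closed forms in the same class. In particular, a continuous solution is an $L^p$ solution for every $p$.
\end{remark}

Here are our main results.

\begin{theorem}\label{manifold}
For every $p>1$ there are a compact smooth almost K\"ahler four-manifold $(M,\Omega,J)$ and a function $F\in C^\infty(M)$ such that \eqref{CY} has no $L^p$ solution with $[\tw]\in[\Omega]+H^+_g$.
\end{theorem}

Yau's theorem remains true on compact K\"ahler orbifolds. On almost K\"ahler orbifolds it fails even if no condition is put on the class.

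\begin{theorem}\label{orbifold}
For every $p>1$ there are a compact almost K\"ahler four-orbifold $(M,\Omega,J)$ with ten isolated singular points and a smooth function $F$ such that \eqref{CY} has no $L^p$ solution in any cohomology class. In particular, no symplectic form compatible with $J$ has volume form $e^F\Omega^2$.
\end{theorem}

Both theorems come from one construction, which applies to many surfaces of general type. Call a triple $(M,\eta,G)$ \emph{admissible} if
\begin{enumerate}[(1)]
\item $M$ is a compact connected complex surface, which may have finitely many orbifold points modelled on $\C^2/\Gamma$ with $\Gamma\subset SU(2)$;
\item $\eta$ is a holomorphic two-form whose divisor is a smooth connected curve $\Sigma$ of genus at least two, disjoint from the orbifold points;
\item $G$ is a finite group, possibly trivial, of automorphisms of $M$ preserving $\eta$.
\end{enumerate}
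At orbifold points, tensors are understood in uniformizing charts. De Rham theory and Poincar\'e duality then hold with real coefficients \cite{Sa}. We put
\[
\beta=[\re\eta]\in H^2(M,\R).
\]
Then $\beta^2>0$ and $\beta\cdot\Sigma=0$. By adjunction, $\Sigma^2=\operatorname{genus}(\Sigma)-1>0$.

\begin{theorem}\label{general}
Let $(M,\eta,G)$ be admissible and let $p>1$. There are a smooth $G$-invariant almost K\"ahler structure $(\Omega,J)$ on $M$, inducing the complex orientation, and a smooth $G$-invariant function $F$ with the following properties.
\begin{enumerate}[(1)]
\item The curve $\Sigma$ is $J$-holomorphic, and $[\Omega]=\beta+t[\Sigma]$ for some $t>0$.
\item Equation \eqref{CY} has no $L^p$ solution $\tw$ such that the intersection form is positive semidefinite on the span of $[\tw]$ and $\beta$.
\end{enumerate}
\end{theorem}

\begin{remark}
For example, let $M\subset\PP^3$ be a smooth surface of degree at least five and let $G$ be trivial. Then $M$ is simply connected, and there is no solution satisfying \eqref{class} for $H^+=(H^{2,0}\oplus H^{0,2})_\R\oplus\R c_1(M)$.
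\end{remark}

We also show that the Laplacian estimates of \cite{Ya,CH,Chu} have no analogue for \eqref{CY} and \eqref{class}, however many derivatives of $F$ are controlled.

\begin{theorem}\label{blowup}
Let $(M,\eta,G)$ be admissible. There are a smooth $G$-invariant almost K\"ahler structure $(\Omega,J)$ and, for all small $q>0$, smooth $G$-invariant symplectic forms $\omega_q$ compatible with $J$, such that $F_q=\log(\omega_q^2/\Omega^2)$ converges in $C^\infty(M)$ as $q\to0$, while
\[
[\omega_q]=\beta+2\pi q[\Sigma],\qquad \inf_\Sigma\tr_\Omega\omega_q\geq\frac cq
\]
for a constant $c>0$. On the manifold used for Theorem \ref{manifold}, all these classes lie in $[\Omega]+H^+_g$.
\end{theorem}

\begin{remark}
Two questions are not settled here. Donaldson \cite{Do} conjectured a priori bounds for solutions in the \emph{fixed} class of a taming form. This would imply existence when $b^+=1$. Our examples have $b^+>1$, and the limit class $\beta$ contains no taming form, so they do not contradict that conjecture. Also, on smooth manifolds we do not exclude solutions in all cohomology classes, as we do on the orbifold of Theorem \ref{orbifold}.
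\end{remark}

The idea of the proof is the following. On a K\"ahler surface, the Hodge index theorem allows a class of positive square to vanish only on curves of negative square. A large Nijenhuis tensor removes this restriction. On a square root of the canonical bundle of $\Sigma$ we write down a smooth non-integrable almost complex structure for which \eqref{CY} reduces to a first order ordinary differential equation. Some of its solutions have a smooth positive volume form and give $\Sigma$ zero area. We glue such a solution to the symplectic form $\re\eta$ on $M\setminus\Sigma$. A uniqueness argument then shows that any solution in the classes considered equals this singular one.

Several ingredients come from earlier work. The uniqueness argument is a weak form of the one of Calabi and Donaldson \cite{Do}. McDuff \cite{Mc} used the invariant one-forms on circle bundles over a hyperbolic surface to construct symplectic manifolds with disconnected contact boundary. A Cauchy--Riemann operator with an antilinear term on the normal bundle of a canonical curve appears in the work of Lee--Parker \cite{LP} on Gromov--Witten invariants. The surface in Theorem \ref{orbifold} is one of Persson's double planes with maximal Picard number \cite{Pe}.

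\section{Some computations on a line bundle}
Let $\Sigma$ be a compact Riemann surface of genus at least two, and let $N\to\Sigma$ be a holomorphic line bundle with an isomorphism $N^2\cong K_\Sigma$. Let $w=x+iy$, $y>0$, be a local uniformizing coordinate. Choose a linear fibre coordinate $z=|z|e^{i\vartheta}$ so that the squaring map $N\to K_\Sigma$ is $(w,z)\mapsto z^2dw$. Then
\[
\lambda=z^2dw,\qquad r^2=2y|z|^2
\]
are globally defined on $N$, because $|dw|/y$ is globally defined on $\Sigma$. We identify $\Sigma$ with the zero section. On $N\setminus\Sigma$ we put $\rho=\log r$ and
\[
e^0=\im(\partial\log r^2)=d\vartheta-\frac{dx}{2y},\qquad
\tau=e^1+ie^2=\frac{\lambda}{r^2}=e^{2i\vartheta}\frac{dw}{2y}.
\]
We abbreviate $e^{12}=e^1\wedge e^2$, and so on. Differentiating gives $de^0=-dx\wedge dy/(2y^2)$ and $d\tau=2ie^0\wedge\tau$, that is,
\begin{equation}\label{structure}
de^0=-2e^{12},\qquad de^1=-2e^{02},\qquad de^2=2e^{01}.
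\end{equation}
The forms $r^2e^0$, $r^2e^1=\re\lambda$ and $e^{12}=dx\wedge dy/(4y^2)$ are smooth on all of $N$, and $r^2d\rho\wedge e^{012}$ is a smooth positive volume form on $N$. By the Gauss--Bonnet formula,
\begin{equation}\label{area}
\int_\Sigma e^{12}=\pi\deg N.
\end{equation}
We set $V=\int_{\{r=1\}}e^{012}>0$. For radial functions a prime denotes $d/d\rho$. If $f$ and $h$ are radial and $\gamma=fe^0+he^1$, then \eqref{structure} gives
\begin{equation}\label{square}
(d\gamma)^2=2(h^2-f^2)'\,d\rho\wedge e^{012}.
\end{equation}

Fix a real number $k>3$ and put $\nu=e^0+ke^1$. Let $J_k$ be the almost complex structure on $N\setminus\Sigma$ whose $(1,0)$-forms are spanned by
\[
\tau\qquad\text{and}\qquad\zeta=d\rho+i\nu.
\]

\begin{lemma}\label{Jsmooth}
The structure $J_k$ extends smoothly to $N$. At points of $\Sigma$ it equals the complex structure of $N$.
\end{lemma}

\begin{proof}
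We have $\zeta=dz/z+dw/(2iy)+\frac{ik}{2}(\tau+\bar\tau)$ and $z\bar\tau=\bar z\,d\bar w/(2y)$. Hence the $(1,0)$-forms are also spanned by
\[
dw\qquad\text{and}\qquad dz+\frac{ik}{4y}\,\bar z\,d\bar w.
\]
These two forms are smooth. Together with their conjugates they form a coframe at every point, and at $z=0$ they reduce to $dw$ and $dz$.
\end{proof}

For a radial function $u$, define the closed two-form
\begin{equation}\label{ansatz}
\omega[u]=d(u'\nu+2ue^0).
\end{equation}
This is $d\gamma$ with $f=u'+2u$ and $h=ku'$.

\begin{lemma}\label{calculus}
The form $\omega[u]$ is of type $(1,1)$ for $J_k$. Moreover:
\begin{enumerate}[(1)]
\item It is positive at the points where $f'>0$ and $(h^2-f^2)'>0$.
\item If $\chi$ is a smooth convex function with $\chi(0)=0$, then $\omega[\chi(u)]\geq\dot\chi(u)\,\omega[u]$. Here a dot denotes the derivative of a function of one variable.
\item If $u=\varphi(r^2)$ with $\varphi$ smooth up to $0$, then $\omega[u]$ extends smoothly across $\Sigma$. At points of $\Sigma$,
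\begin{equation}\label{oncurve}
\omega[u]=4\dot\varphi(0)\cdot 2y\,i\,dz\wedge d\bar z-4\varphi(0)\,e^{12}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{structure} and $e^0=\nu-ke^1$, we have $d\nu=2(k^2-1)e^{12}-2k\,\nu\wedge e^2$. Therefore
\begin{equation}\label{expansion}
\omega[u]=(u''+2u')\,d\rho\wedge\nu+\big(2(k^2-1)u'-4u\big)e^{12}-2ku'\,(d\rho\wedge e^1+\nu\wedge e^2).
\end{equation}
The three two-forms on the right are $\frac i2\zeta\wedge\bar\zeta$, $\frac i2\tau\wedge\bar\tau$ and $\re(\zeta\wedge\bar\tau)$. So $\omega[u]$ is of type $(1,1)$. Its first diagonal coefficient is $f'$, and its square is given by \eqref{square}. This proves (1).

Substituting $\chi(u)$ in \eqref{expansion}, we find
\[
\omega[\chi(u)]=\dot\chi(u)\,\omega[u]+\ddot\chi(u)\,(u')^2\,d\rho\wedge\nu+4\big(u\dot\chi(u)-\chi(u)\big)e^{12}.
\]
Convexity and $\chi(0)=0$ make the last two terms semipositive. This proves (2).

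For (3), write $\varphi(s)=\varphi(0)+s\varphi_1(s)$ with $\varphi_1$ smooth. Then
\[
\omega[u]=d\Big(2\dot\varphi(r^2)\,(r^2e^0+k\re\lambda)+2\varphi_1(r^2)\,r^2e^0\Big)-4\varphi(0)e^{12},
\]
which is smooth. At points of $\Sigma$ the forms $r^2e^0$, $\lambda$ and $d\lambda$ vanish, while $d(r^2e^0)=2y\,i\,dz\wedge d\bar z$. This gives \eqref{oncurve}.
\end{proof}

Put $\kappa=k^2-9>0$. By \eqref{square}, if
\begin{equation}\label{ODE}
k^2(u')^2-(u'+2u)^2=\kappa r^2-q^2
\end{equation}
for a constant $q$, then
\begin{equation}\label{volume}
\omega[u]^2=4\kappa\,r^2d\rho\wedge e^{012}.
\end{equation}
The right hand side is a smooth positive volume form on all of $N$, and it does not depend on $u$ or $q$.

We call $u$ a \emph{singular profile} if it is a smooth solution of \eqref{ODE} with $q=0$ on $\{0<r\leq1\}$, the functions $u,u',u''$ are positive, and $u\to0$ as $r\to0$. By Lemma \ref{calculus}(1), the form $\omega[u]$ is then positive on $\{0<r\le1\}$. The function $u=r$ is a singular profile. The next lemma provides a more singular one.

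\begin{lemma}\label{profile}
Let $p>1$, and let $k>3$ be so large that $\alpha=\frac{2}{k-1}<2(1-\frac1p)$. Then there is a singular profile $u$ such that $\omega[u]$ is not in $L^p$ on any neighbourhood of $\Sigma$.
\end{lemma}

\begin{proof}
Note that $\alpha<1$. Equation \eqref{ODE} with $q=0$ holds if
\[
u'=\Phi(u,r):=\frac{2u+\sqrt{4k^2u^2+(k^2-1)\kappa r^2}}{k^2-1}.
\]
For $r>0$ the function $\Phi$ is smooth and uniformly Lipschitz in $u$, so solutions exist for all $\rho$. For $u>0$ it is strictly increasing in both variables, with positive partial derivatives, and
\[
\alpha u\leq\Phi(u,r)\leq\alpha u+r.
\]
Take the solution with value $A=1+\frac1{1-\alpha}$ at $\rho=0$. On any interval $[\rho,0]$ where it is positive,
\[
0\leq(e^{-\alpha\rho}u)'\leq e^{(1-\alpha)\rho}.
\]
Integrating, we see that $u$ stays positive and that
\[
r^\alpha\leq u\leq Ar^\alpha\qquad\text{for }0<r\leq1.
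\]
It follows that $u'>0$ and $u''>0$, so $u$ is a singular profile. Also $f=u'+2u\to0$ as $r\to0$. By \eqref{expansion},
\[
\int_{\{0<r<s\}}\omega[u]\wedge e^{12}=V\,f|_{r=s}\geq2Vs^\alpha.
\]
The set $\{r<s\}$ has volume $O(s^2)$. If $\omega[u]$ were in $L^p$, H\"older's inequality would bound the left hand side by $Cs^{2(1-1/p)}$. This is impossible for small $s$.
\end{proof}

\section{The singular solution}
In this section $(M,\eta,G)$ is admissible and $N$ is the normal bundle of $\Sigma$. Norms of forms are taken with respect to a fixed smooth metric.

Near a point of $\Sigma$, choose holomorphic coordinates $(W,Z)$ such that $\Sigma=\{Z=0\}$, the restriction $w=W|_\Sigma$ is a uniformizing coordinate, and
\[
\eta=\big(2Z+O(Z^2)\big)\,dZ\wedge dW.
\]
Then $z=dZ$ is a fibre coordinate on $N$, and $z^2dw$ is independent of the choices. This defines an isomorphism $N^2\cong K_\Sigma$, so Section 2 applies. The group $G$ acts on $N$ preserving $\lambda$, and it acts on $\Sigma$ by hyperbolic isometries. Hence it preserves $r$, the forms $e^j$ and $J_k$.

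\begin{lemma}\label{tube}
There is a $G$-equivariant diffeomorphism from a tube $T=\{r<r_0\}\subset N$ onto a neighbourhood of $\Sigma$ in $M$, equal to the identity on $\Sigma$, under which
\[
\eta=d(\lambda+\xi),\qquad |\xi|\leq Cr^3,\qquad |d\xi|\leq Cr^2,
\]
for a smooth $G$-invariant one-form $\xi$.
\end{lemma}

\begin{proof}
Choose a $G$-invariant Hermitian metric, identify $N$ with the orthogonal complement of $T\Sigma$, and use the exponential map. Since this complement is a complex line bundle, the map has the form
\[
Z=z+O(|z|^2),\qquad W=w+a(w)z+O(|z|^2)
\]
with $a$ smooth. Thus $dZ\wedge dW=dz\wedge dw+O(r)$, and the closed form $\mu=\eta-d\lambda$ is $O(r^2)$. Let $m_s$ be multiplication by $s$ on the fibres, and let $X$ be the radial vector field $r\partial_r$. Then $\xi=\int_0^1s^{-1}m_s^*(\iota_X\mu)\,ds$ is smooth and invariant, with $d\xi=\mu$ and $|\xi|\le Cr^3$.
\end{proof}

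From now on we take $r_0<1$ and regard $T$ as a subset of $M$. We fix a smooth function $\psi:\R\to[0,1]$ with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$.

\begin{lemma}\label{gluing}
Let $k>3$ and let $u$ be a singular profile. There are a number $0<r_1<r_0/4$, a smooth almost complex structure $J$ on $M$, and a symplectic form $\omega_0$ on $M\setminus\Sigma$ compatible with $J$, both $G$-invariant, with the following properties.
\begin{enumerate}[(1)]
\item On $\{r\leq3r_1\}$ we have $J=J_k$.
\item Outside $T$ we have $\omega_0=\re\eta$. On $T\setminus\Sigma$ we have $\omega_0=d\gamma_0$, where $\gamma_0=\re(\lambda+\xi)$ near $\{r=r_0\}$ and $\gamma_0=u'\nu+2ue^0$ on $\{0<r\leq4r_1\}$.
\item The form $\omega_0^2$ extends to a smooth positive volume form $\sigma$ on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $M\setminus\Sigma$ we have $(\re\eta)^2=\frac12\eta\wedge\bar\eta>0$. For small $\varepsilon>0$, put
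\[
\gamma_1=\re\big(\lambda+\psi(r/\varepsilon)\,\xi\big).
\]
Then $d\gamma_1=\re\eta$ for $r\geq2\varepsilon$. On $\{r\leq2\varepsilon\}$, Lemma \ref{tube} gives $|d\gamma_1-\re d\lambda|\leq Cr^2$, with $C$ independent of $\varepsilon$. Moreover $|d\lambda|\leq Cr$, and $(\re d\lambda)^2$ is at least $r^2$ times a fixed positive volume form. So we can fix $\varepsilon$ such that $(d\gamma_1)^2>0$ on $T\setminus\Sigma$. For $r\leq\varepsilon$ we have $\gamma_1=r^2e^1$.

Choose $r_1$ with $4r_1<\varepsilon/2$ and $\kappa(4r_1)^2<(\varepsilon/2)^4$. Then there is a smooth positive radial function $P$ with $P'>0$ such that
\[
P=\kappa r^2\ \text{ for }r\leq4r_1,\qquad P=r^4\ \text{ for }r\geq\varepsilon/2.
\]
Choose a smooth radial function $S$ on $\{r>0\}$ which vanishes for $r\geq\varepsilon/2$ and satisfies
\[
\sqrt P\sinh S=u'+2u,\qquad \sqrt P\cosh S=ku'\qquad\text{for }0<r\leq4r_1.
\]
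This is possible by \eqref{ODE} and $u'>0$. Define
\[
\gamma_0=\sqrt P\,(\sinh S\;e^0+\cosh S\;e^1)\ \text{ on }\{0<r\leq\varepsilon\},\qquad \gamma_0=\gamma_1\ \text{ on }\{r\ge\varepsilon\}.
\]
By \eqref{square}, $(d\gamma_0)^2>0$ on $T\setminus\Sigma$. This gives a symplectic form $\omega_0$ satisfying (2). Property (3) follows from \eqref{volume}.

On $\{0<r\leq4r_1\}$ the form $\omega_0=\omega[u]$ is compatible with $J_k$. Choose a $G$-invariant Riemannian metric $g_0$ on $M\setminus\Sigma$ which equals $\omega_0(\cdot,J_k\cdot)$ on $\{0<r\leq3r_1\}$. Write $\omega_0=g_0(K\cdot,\cdot)$ and put $J=K(-K^2)^{-1/2}$. This is a smooth invariant almost complex structure compatible with $\omega_0$. It equals $J_k$ on $\{0<r\leq3r_1\}$, so it extends across $\Sigma$ by Lemma \ref{Jsmooth}.
\end{proof}

Next we approximate $\omega_0$ by smooth semipositive forms in a fixed class.

\begin{lemma}\label{approx}
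For small $\delta>0$ there is a smooth, closed, $G$-invariant, semipositive $(1,1)$-form $\theta_\delta$ on $(M,J)$ such that
\begin{enumerate}[(1)]
\item $\theta_\delta$ is positive outside the set $\Sigma\cup\{0<r\le r_1,\ u\leq\delta\}$;
\item $\theta_\delta\to\omega_0$ pointwise on $M\setminus\Sigma$ as $\delta\to0$;
\item $[\theta_\delta]=\beta$.
\end{enumerate}
Moreover, $\int_M\sigma=\beta^2$.
\end{lemma}

\begin{proof}
Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,1]$, $\dot\chi>0$ on $(1,\infty)$, and $\chi(s)=s-2$ for $s\geq3$. Assume $3\delta<u|_{r=r_1}$ and put
\[
v_\delta=\delta\chi(u/\delta)+2\delta\,\psi(r/r_1).
\]
Then $v_\delta=0$ near $\Sigma$ and $v_\delta=u$ for $r\geq2r_1$. Define $\theta_\delta=\omega[v_\delta]$ on $\{r<3r_1\}$ and $\theta_\delta=\omega_0$ elsewhere. This is a smooth closed invariant $(1,1)$-form.

On $\{0<r\leq r_1\}$, Lemma \ref{calculus}(2) gives $\theta_\delta\geq\dot\chi(u/\delta)\,\omega_0$. On any fixed compact subset of $\{0<r<3r_1\}$ and for $\delta$ small,
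\[
v_\delta=u-2\delta\big(1-\psi(r/r_1)\big),
\]
so $\theta_\delta=\omega_0+O(\delta)$ there. This proves semipositivity, (1) and (2).

On $T$, the form $\theta_\delta$ has a smooth primitive which vanishes near $\Sigma$ and equals $\re(\lambda+\xi)$ near $\{r=r_0\}$. Hence $\theta_\delta-\re\eta$ is exact on $M$, which is (3).

Finally, by \eqref{square} and \eqref{volume}, the integrals of $\theta_\delta^2$ and of $\sigma$ over $\{r<3r_1\}$ are both equal to $2V\kappa(3r_1)^2$. The two forms agree on the complement. Thus $\int_M\sigma=\int_M\theta_\delta^2=\beta^2$.
\end{proof}

\begin{lemma}\label{background}
There is a smooth $G$-invariant symplectic form $\Omega$ on $M$, compatible with $J$, such that $[\Omega]=\beta+t[\Sigma]$ with $t>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{calculus}(3), the form
\[
\Theta=\omega\big[(r^2-1)\big(1-\psi(r/r_1)\big)\big]
\]
is a smooth closed invariant $(1,1)$-form supported in $\{r\leq2r_1\}$. By \eqref{oncurve}, it is positive on $\{r\leq r_2\}$ for some $r_2\in(0,r_1)$. Fix a small $\delta<u|_{r=r_2}$. Then $\theta_\delta$ is semipositive on $M$ and positive on the compact set $M\setminus\{r<r_2\}$. So $\Omega=\theta_\delta+s\Theta$ is positive for small $s>0$.

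By the Thom isomorphism, a closed two-form with compact support in $T$ represents a multiple of $[\Sigma]$. Hence $[\Omega]=\beta+t[\Sigma]$, where $t\,\Sigma^2=\int_\Sigma\Omega>0$.
\end{proof}

\section{Nonexistence and the failure of the Laplacian estimate}
We keep the notation of Section 3 and define the smooth function
\[
F=\log(\sigma/\Omega^2).
\]

\begin{lemma}\label{unique}
Let $\tw$ be an $L^1$ solution of \eqref{CY} with $b=0$. If $([\tw]-\beta)^2\geq0$, then $\tw=\omega_0$ almost everywhere.
\end{lemma}

\begin{proof}
By Definition \ref{weak} and Lemma \ref{approx}, $[\tw]^2=\int_M\sigma=\beta^2$. So the hypothesis says that $[\tw]\cdot\beta\leq\int_M\sigma$. Since $\theta_\delta$ is a smooth representative of $\beta$,
\[
\int_M\tw\wedge\theta_\delta=[\tw]\cdot\beta\leq\int_M\sigma.
\]
The integrands are nonnegative. Letting $\delta\to0$ and using Fatou's lemma, we obtain
\begin{equation}\label{fatou}
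\int_{M\setminus\Sigma}\tw\wedge\omega_0\leq\int_M\sigma.
\end{equation}
At almost every point, let $\mu_1,\mu_2>0$ be the eigenvalues of $\tw$ with respect to $\omega_0$. Both forms have square $\sigma$, so $\mu_1\mu_2=1$. Hence
\[
\tw\wedge\omega_0=\frac{\mu_1+\mu_2}{2}\,\sigma\geq\sigma,
\]
with equality only if $\mu_1=\mu_2=1$. By \eqref{fatou}, equality holds almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Choose $k$ and $u$ by Lemma \ref{profile}, and construct $J$, $\omega_0$, $\Omega$ and $F$ as above. Property (1) follows from Lemmas \ref{Jsmooth} and \ref{background}. Suppose that $\tw$ is an $L^p$ solution as in (2). After multiplying $\tw$ by $e^{-b/2}$, we may assume $b=0$. Since $([\tw]-\beta)^2\geq0$, Lemma \ref{unique} gives $\tw=\omega_0$ almost everywhere. But $\omega_0=\omega[u]$ near $\Sigma$, and this form is not in $L^p$, a contradiction.
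\end{proof}

For Theorems \ref{manifold} and \ref{orbifold} it remains to choose the triple.

\begin{proof}[Proof of Theorem \ref{manifold}]
Let $A=\C^2/\Z[i]^2$, and let $Q\subset SU(2)$ be the quaternion group of order eight generated by
\[
(z_1,z_2)\mapsto(iz_1,-iz_2),\qquad (z_1,z_2)\mapsto(z_2,-z_1).
\]
Each nontrivial element of $Q$ has finitely many fixed points on $A$. Write $H^2(A,\R)=\Lambda^+\oplus\Lambda^-$, the sum of the constant self-dual and anti-self-dual forms. The group $Q$ acts trivially on $\Lambda^+$. On $\Lambda^-\cong\mathfrak{su}(2)$ it acts through the rotations by $\pi$ about three orthogonal axes. Hence $H^2(A,\R)^Q=\Lambda^+$ is positive definite.

Let $L_0$ be a very ample line bundle on the projective surface $A/Q$. By Bertini's theorem, $L_0^2$ has a section whose divisor is smooth and avoids the images of the fixed points. Let $L$ and $s\in H^0(A,L^2)$ be the pullbacks. Then $Q$ acts on $L$ and fixes $s$. The divisor $D$ of $s$ is smooth and ample, so it is connected and has genus $1+D^2/2\geq2$. Put
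\[
M=\{\ell\in L:\ell^2=s\},\qquad \eta=\pi^*(dz_1\wedge dz_2),\qquad G=Q\times\Z/2,
\]
where $\pi:M\to A$ is the projection and $\Z/2$ acts by $\ell\mapsto-\ell$. The surface $M$ is smooth and connected. The form $\eta$ is $G$-invariant, and its divisor is the ramification curve $\Sigma\cong D$. So the triple is admissible. Also
\[
H^2(M,\R)^G=\pi^*H^2(A,\R)^Q
\]
is positive definite.

Let $g$ be any $G$-invariant metric on $M$. The anti-self-dual harmonic part of an invariant class is invariant and has nonpositive square, so it vanishes. Thus
\begin{equation}\label{invariant}
H^2(M,\R)^G\subset H^+_g.
\end{equation}
Now take $\Omega$, $J$ and $F$ from Theorem \ref{general}. By \eqref{invariant}, the positive definite space $H^+_g=[\Omega]+H^+_g$ contains $\beta$. By Theorem \ref{general}(2), no $L^p$ solution has its class in this space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbifold}]
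Consider the octic curve in $\PP^2$ given by
\[
x_0x_1\big(x_0^6+x_1^6+x_2^6-2x_0^3x_1^3-2x_1^3x_2^3-2x_2^3x_0^3\big)=0.
\]
The sextic factor is the pullback, under $X_j=x_j^3$, of a smooth conic tangent to the three coordinate lines. So the sextic is smooth away from these lines. Its equation can be written as
\[
(x_1^3-x_2^3)^2=x_0^3\,(2x_1^3+2x_2^3-x_0^3).
\]
Hence it meets $\{x_0=0\}$ at three points. At each of them it has an ordinary cusp whose tangent is transverse to the line. The same holds for the other two coordinate lines. The octic therefore has the following singular points: six of type $D_5$ on $\{x_0x_1=0\}$, three of type $A_2$ on $\{x_2=0\}$, and one of type $A_1$ at $[0:0:1]$.

Let $\pi:M\to\PP^2$ be the double cover branched along the octic. It has ten rational double points of these types, and $K_M=\pi^*\mathcal O(1)$. The preimage of a general line is a smooth connected curve of genus three which avoids the singular points. It is the divisor of a holomorphic two-form $\eta$, so $(M,\eta,\{1\})$ is admissible.

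By the formulas for double covers with simple singularities \cite[Section V.22]{BHPV}, the minimal resolution $\hat M$ has $K^2=2$, $p_g=3$ and $\chi(\mathcal O)=4$. So $b^+(\hat M)=7$, its signature is $K^2-8\chi(\mathcal O)=-30$, and $b^-(\hat M)=37$. The exceptional curves span a negative definite subspace of dimension
\[
6\cdot5+3\cdot2+1=37.
\]
Its orthogonal complement is $H^2(M,\R)$, which is therefore positive definite. Thus Theorem \ref{general}(2) excludes $L^p$ solutions in every class.
\end{proof}

For the last theorem we smooth the profile $u=r$ by exact solutions of \eqref{ODE}. They play the role that the Eguchi--Hanson metrics play for the cone $\C^2/\{\pm1\}$, and they are constructed in the Appendix.

\begin{proof}[Proof of Theorem \ref{blowup}]
Apply Section 3 with $k=6$ and $u=r$ to obtain $J$, $\omega_0$, $\sigma$ and $\Omega$. Let $u_q$ be the functions of Lemma \ref{smoothing}. Define
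\[
\omega_q=\omega\big[u_q+\psi(r/r_1)(r-u_q)\big]\ \text{ on }\{r<3r_1\},\qquad \omega_q=\omega_0\ \text{ elsewhere}.
\]
By Lemma \ref{calculus}(3), this is a smooth closed invariant $(1,1)$-form on $M$.

On $\{r\leq r_1\}$ it equals $\omega[u_q]$. There it is positive by Lemma \ref{smoothing}, and its square is $\sigma$ by \eqref{volume}. Outside $\{r<2r_1\}$ it equals $\omega_0$. On $\{r_1\leq r\leq2r_1\}$ it converges smoothly to $\omega_0$. Hence $\omega_q$ is positive for small $q$, and $\omega_q^2\to\sigma$ in $C^\infty(M)$.

By \eqref{oncurve} and Lemma \ref{smoothing}(1), at points of $\Sigma$ we have
\[
\omega_q=\frac{27}{q}\,y\,i\,dz\wedge d\bar z+2q\,e^{12}.
\]
This gives $\tr_\Omega\omega_q\geq c/q$ on $\Sigma$. By \eqref{area}, it also gives $\int_\Sigma\omega_q=2\pi q\,\Sigma^2$. Since $\omega_q-\theta_\delta$ has compact support in $T$, it follows that $[\omega_q]=\beta+2\pi q[\Sigma]$. The last assertion of the theorem follows from \eqref{invariant}.
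\end{proof}

\section{Appendix}
We solve \eqref{ODE} for $k=6$ and $q>0$. In this case $\kappa=27$.

\begin{lemma}\label{smoothing}
Let $k=6$. For every $q>0$ there is a solution $u_q$ of \eqref{ODE} on $\{r>0\}$ such that
\begin{enumerate}[(1)]
\item $u_q$ is a smooth function of $r^2$ up to $r=0$, and $u_q=-\frac q2+\frac{27}{8q}r^2+O(r^4)$;
\item $\omega[u_q]$ is positive on all of $N$;
\item $u_q\to r$ in $C^\infty_{\mathrm{loc}}(\{r>0\})$ as $q\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first take $q=1$ and call the solution $U$. Put $f=U'+2U$ and $h=6U'$. Equation \eqref{ODE} reads
\begin{equation}\label{first}
h^2-f^2=27r^2-1.
\end{equation}
It holds if
\begin{equation}\label{root}
35U'=2U+D,\qquad D=\sqrt{144U^2+945r^2-35},
\end{equation}
and then $D=6h-f$.

With $s=r^2$ and $U=-\frac12+Y(s)$, equation \eqref{root} becomes
\[
s\frac{dY}{ds}=-Y+\frac{27}{4}s+R(s,Y),
\]
where $R$ is holomorphic near the origin and vanishes there to second order. The coefficient $-1$ of $Y$ is not a positive integer. So the theorem of Briot and Bouquet \cite[Section 11.1]{Hi} gives a unique holomorphic solution with $Y(0)=0$. It is real for real $s$ by uniqueness, and $Y=\frac{27}{8}s+O(s^2)$. As $\rho\to-\infty$, we have $f\to-1$, $h\to0$ and $D\to1$.

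Continue this solution to the maximal interval $(-\infty,\rho_+)$ on which $D>0$. By the definitions of $f$ and $h$, we have $h'+2h=6f'$. Differentiating \eqref{first}, we then get
\begin{equation}\label{monotone}
f'=\frac{27r^2+2h^2}{D}>0,\qquad (r^2h)'=6r^2f'>0.
\end{equation}
In particular $h>0$. Put $E=h-2f=4(U'-U)$. By \eqref{first} and \eqref{monotone},
\begin{equation}\label{Eeq}
E'=4f'-2h=\frac{108r^2-4h^2+2fh}{D}=\frac{4+2fE}{D}.
\end{equation}
Now $E\to2$ as $\rho\to-\infty$, and $E'>0$ at any zero of $E$. Hence $E>0$, that is, $h>2f$. Consequently
\begin{equation}\label{Dbound}
D>\tfrac{11}{2}h,\qquad D>11f.
\end{equation}
Suppose $\rho_+<\infty$. The right hand side of \eqref{root} grows at most linearly in $U$, so $U$ stays bounded near $\rho_+$. By \eqref{monotone} and \eqref{Dbound}, $D$ stays away from zero there. So the solution extends past $\rho_+$, a contradiction. Thus $\rho_+=\infty$. By \eqref{first}, \eqref{monotone} and Lemma \ref{calculus}(1) and (3), the form $\omega[U]$ is positive on $N$.

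For $r\geq1$, equation \eqref{first} gives $h\geq5r$, so $D\geq4r$. By \eqref{Eeq} and \eqref{Dbound},
\[
E'\leq\frac{2}{11}E+\frac1r.
\]
Hence $0<E\leq Cr^{2/11}$ for $r\geq1$. Since $(U/r)'=E/(4r)$, there is a constant $\ell$ such that
\[
U=\ell r+O(r^{2/11}),\qquad U'=U+\tfrac14E=\ell r+O(r^{2/11})\qquad\text{as }r\to\infty.
\]
Substituting in \eqref{first} gives $\ell^2=1$, and $h>0$ gives $\ell=1$.

Finally, regard $U$ as a function of $r$ and put $u_q(r)=qU(r/q)$. This function solves \eqref{ODE}, and (1) and (2) hold for the same reasons as for $U$. For $r\geq q$ we have
\[
|u_q-r|\leq Cq^{9/11}r^{2/11},\qquad 35u_q'=2u_q+\sqrt{144u_q^2+945r^2-35q^2}.
\]
On compact subsets of $\{r>0\}$, the expression under the root converges uniformly to $(33r)^2>0$. Differentiating the equation repeatedly gives (3).
\end{proof}

\end{document}
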